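\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Id}{Id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Lagrangian solutions that are not Eulerian]{Lagrangian solutions to the Euler equations with integrable vorticity that are not Eulerian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The first part of this paper shows that Lagrangian, or equivalently renormalized, solutions of the 2D Euler equations need not be weak solutions, and that they satisfy an $h$-principle. For every $p<4/3$, every continuous curve of probability measures is a limit of Lagrangian solutions with nonnegative vorticity in $L^p$. The exponent is optimal. The second part shows that in three dimensions such spurious solutions arise as inviscid limits. We construct axisymmetric Navier--Stokes flows with nonnegative vorticity, bounded energy and initial vorticities converging in $L^1$, whose limit is Lagrangian but does not solve the Euler equations.
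\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the two classical descriptions of an ideal fluid when the vorticity has low integrability. The Lagrangian description says that vorticity is carried by the particles. The Eulerian description is the balance of momentum. Much work has gone into deriving the first from the second. We study the opposite implication and show that it fails, both in the plane and for inviscid limits in space.

We begin with the planar vorticity equation
\begin{equation}\label{E}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=k*\omega,\qquad k(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
If $\omega\in L^p$ with $p<4/3$, the product $u\omega$ need not be integrable, and \eqref{E} can be read in three ways. A \emph{weak} (or \emph{Eulerian}) solution satisfies the symmetrized form of \eqref{E}, which is equivalent to the velocity formulation when the energy is locally finite \cite{Delort91,Schochet}. A \emph{renormalized} solution is one for which the bounded functions of $\omega$ are transported by $u$ \cite{DL}. A \emph{Lagrangian} solution is constant along the flow of $u$. Building on \cite{BC}, Crippa, Nobili, Seis and Spirito \cite{CNSS} proved that the last two notions coincide for all integrable vorticities. Below the exponent $4/3$ they are commonly taken as the definition of a solution; see \cite{Lions,CS,BBC,CNSS}.

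Weak solutions are renormalized if $p\ge2$ \cite{DL,LMN}, and more generally if $p\ge3/2$ \cite{ColomboSorella}. For $p$ close to $1$ there are weak solutions that are not renormalized \cite{BCK}. Solutions obtained by vanishing viscosity \cite{CS,CNSS} or by smoothing the datum \cite{BBC} have both properties. To our knowledge, it has remained open whether a Lagrangian solution with $p<4/3$ must be a weak solution. Our first result says that it need not be, and that Lagrangian solutions can imitate any evolution at all.

\begin{theorem}\label{T1}
Let $1\le p<4/3$, and let $(\mu_t)_{t\in[0,T]}$ be any narrowly continuous curve of probability measures on $\R^2$. There are Lagrangian and renormalized solutions $\omega^n\in C([0,T];L^p(\R^2))$ of \eqref{E}, nonnegative, compactly supported and of mass one, such that $\omega^n(t)\to\mu_t$ narrowly, uniformly in $t$. For $p\ge4/3$ this statement is false.
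\end{theorem}

These solutions conserve every Casimir, and for $p>1$ they have locally finite energy. Our construction also gives a vortex of one sign that propels itself through a fluid at rest at infinity. It gives, moreover, a single initial datum whose centre of vorticity can be steered at will (Corollary \ref{Cor}). Thus, below $4/3$, the renormalized formulation does not contain the balance of momentum. The phenomenon differs from the recent non-uniqueness results \cite{Choi,Coiculescu,HQSZ}, which concern genuine weak solutions. We claim nothing about the uniqueness of those.

The mechanism is an infinite chain of ever smaller vortices, each held in place by the next. Vortices of circulation $\gamma$ at distance $\ell$ exert on each other a force of order $\gamma^2/\ell$. A force applied at scale zero can therefore be passed up the chain if $\gamma\gtrsim\ell^{1/2}$, which is the scaling of $L^{4/3}$. It is also the scaling of the $1/2$-homogeneous steady flows in \cite{LS}. The proof is an iteration in the spirit of Nash and of convex integration \cite{Nash,DLS}, and moving concentrated vortices were used as building blocks in \cite{BCK}. Here, however, no vorticity is created or destroyed: the solution is a countable family of disjoint circular patches in rigid motion. The field of all the other patches is exactly constant on each patch, which is reminiscent of Wolff's series \cite{Wolff}.

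One might hope that physical approximations never produce such solutions. In the plane this is so. If the initial vorticities converge in $L^1$ and the energies are locally bounded, inviscid limits are weak solutions, even when energy concentrates \cite{Delort91,VW}, and they are Lagrangian \cite{CNSS}. Our second result is that the corresponding statement fails in three dimensions, already for axisymmetric flows without swirl.

\begin{theorem}\label{T2}
There is a sequence of smooth axisymmetric solutions without swirl of the 3D Navier--Stokes equations, with vanishing viscosity, bounded energy, nonnegative vorticity and initial vorticities converging in $L^1$, whose limit transports the vorticity in the Lagrangian and renormalized sense but is not a weak solution of the Euler equations.
\end{theorem}

The precise statement is Theorem \ref{T2full}. Delort \cite{Delort92} proved that axisymmetric approximations with nonnegative vorticity either converge strongly in $L^2_{loc}$ or have a limit that does not solve the Euler equations; see also \cite{JX}. We know of no earlier example of the second alternative. The initial vorticities in our example are bounded in $L(\log L)^{1/2}$. This is optimal, because a bound in $L(\log L)^\alpha$ with $\alpha>1/2$ makes the velocities compact \cite{CI}. For the $L^p$ theory with $p>1$, see \cite{NS}.

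The example is a travelling vortex ring with a core of circulation $\Gamma\to0$ and radius about $e^{-1/\Gamma^2}$. Such a core is invisible in $L^1$, but it carries energy of order one, and on its own it would fly off at a speed of order $1/\Gamma$. We trap it at the centre of a singular ring, which it then pulls along. We stress that the initial velocities converge only weakly in $L^2$. Theorem \ref{T2} therefore does not settle the existence problem for axisymmetric vortex sheets, nor the inviscid limit for one fixed datum.

Section \ref{sec:pre} collects definitions and known facts. Section \ref{sec:ring} provides the building block for Theorem \ref{T1}, which is proved in Section \ref{sec:2D}. Section \ref{sec:3D} contains the proof of Theorem \ref{T2} and can be read independently of the two sections before it.

\section{The vorticity equation and its generalized solutions}\label{sec:pre}

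We first fix the notions of solution in the plane, then treat the range $p\ge4/3$, and finally recall the axisymmetric formalism.

\subsection{Weak, renormalized and Lagrangian solutions}
Let $\omega\in C([0,T];L^1(\R^2))$ and $u=k*\omega$.

\begin{definition}[Weak solutions]
We call $\omega$ a weak solution of \eqref{E} if, for all $\varphi\in C_c^\infty(\R^2)$,
\[
\frac d{dt}\int\varphi\,\omega\,dx=\frac12\iint k(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big)\,\omega(t,x)\,\omega(t,y)\,dx\,dy .
\]
\end{definition}

\begin{definition}[Renormalized solutions]
We call $\omega$ a renormalized solution if $\partial_t\beta(\omega)+\nabla\cdot(u\beta(\omega))=0$ in distributions for all bounded $\beta\in C^1(\R)$ that vanish near $0$.
\end{definition}

\begin{definition}[Lagrangian solutions]
We call $\omega$ a Lagrangian solution if there are invertible measure-preserving maps $X(t,\cdot)$ such that, for a.e.\ $x$, the curve $X(\cdot,x)$ is an integral curve of $u$ starting at $x$, and $\omega(t,X(t,x))=\omega(0,x)$.
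\end{definition}

We will use the following result.

\begin{theorem}[\cite{BC}, {\cite[Theorem 1.1]{CNSS}}]\label{Tcnss}
A function $\omega\in C([0,T];L^1(\R^2))$ is a renormalized solution of \eqref{E} if and only if it is a Lagrangian solution.
\end{theorem}

\subsection{Vorticities in $L^{4/3}$}\label{ss:43}
If a renormalized solution is bounded in $L^{4/3}$, then by the Hardy--Littlewood--Sobolev inequality
\[
\iint\frac{|\omega(t,x)||\omega(t,y)|}{|x-y|}\,dx\,dy\le C\|\omega(t)\|_{L^{4/3}}^2 .
\]
We may thus let $\beta$ tend to the identity and symmetrize, and $\omega$ is a weak solution. Moreover, any weak solution consisting of probability densities $\mu_t$ satisfies
\begin{equation}\label{obstruction}
\Big|\int\varphi\,d\mu_t-\int\varphi\,d\mu_0\Big|\le t\,\|\nabla^2\varphi\|_{L^\infty}\qquad\text{for all }\varphi\in C_c^\infty(\R^2),
\end{equation}
and this inequality passes to narrow limits. Taking $\varphi=x_j\chi(x/R)$ with a cut-off $\chi$ and letting $R\to\infty$, we see that a compactly supported curve satisfying \eqref{obstruction} has a fixed centre of mass. A moving Dirac mass therefore cannot be approximated, which proves the last assertion of Theorem \ref{T1}.

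\subsection{Axisymmetric flows}\label{ss:axi}
In cylindrical coordinates $(r,\vartheta,z)$, a flow without swirl has the form
\[
u=\frac1r(-\partial_z\psi\,e_r+\partial_r\psi\,e_z),\qquad \curl u=\omega\,e_\vartheta,\qquad -r\omega=\Big(\partial_r^2-\frac1r\partial_r+\partial_z^2\Big)\psi .
\]
For smooth flows, the Euler equations say that $\omega/r$ is transported by $u$. The stream function is
\begin{equation}\label{green}
\psi(r,z)=\int\frac{\sqrt{rr'}}{2\pi}\,\mathsf F\Big(\frac{(r-r')^2+(z-z')^2}{rr'}\Big)\,\omega(r',z')\,dr'dz',
\end{equation}
where $\mathsf F$ is smooth on $(0,\infty)$ and $\mathsf F(\sigma)=\frac12\log\frac1\sigma+\log8-2+O(\sigma\log\frac1\sigma)$ as $\sigma\to0$. This expansion may be differentiated; see \cite{FS}.

\section{Rings of point vortices with prescribed interior field}\label{sec:ring}

We identify $\R^2$ with $\C$. Outside its support, a radial vortex with centre $a$ and circulation $2\pi\gamma$ induces the velocity $u$ given by $\ii\bar u=\gamma/(z-a)$. We call $\gamma$ its \emph{strength} and $\gamma/(z-a)$ its \emph{field}.

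A uniform circular ring has no field inside and looks like a point vortex from outside. We show that a slight deformation creates any small holomorphic field inside while leaving the exterior field unchanged, and that few vortices suffice for this.

\begin{lemma}\label{Lring}
There are absolute constants $c,C>0$ with the following property. Let $0<h\le1$ and $N\ge2$. Let $f(t,w)$ be $C^2$ in $t\in\R$ and holomorphic in $|w|<1+h$, with
\[
|f|\le ch,\qquad|\partial_tf|\le\Lambda_1,\qquad|\partial_t^2f|\le\Lambda_2 .
\]
Then there are $C^2$ curves $w_1,\dots,w_N$, with $w_l(t)$ determined by $f(t,\cdot)$, such that
\begin{equation}\label{nodes}
\begin{gathered}
\big||w_l|-1-\tfrac34h\big|\le\tfrac h{32},\qquad|w_l-w_{l'}|\ge\tfrac2N\quad(l\ne l'),\\
|\dot w_l|\le C\Lambda_1,\qquad|\ddot w_l|\le C(\Lambda_1^2+\Lambda_2),
\end{gathered}
\end{equation}
and
\begin{equation}\label{ringfield}
\frac1N\sum_{l=1}^N\frac1{w-w_l(t)}=E(t,w)+\begin{cases}-f(t,w)&\text{if }|w|\le1+h/2,\\ 1/w&\text{if }|w|\ge1+h,\end{cases}
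\end{equation}
where $|E|+|\partial_wE|+|\partial_tE|\le Ch^{-3}(1+\Lambda_1)e^{-chN}$.
\end{lemma}

\begin{proof}
Set $\Psi(t,w)=w\exp\int_0^wf(t,w')\,dw'$. If $c$ is small, then $|\partial_w\Psi-1|\le h/64$ and $|\Psi-w|\le h/32$. Hence $\Psi$ is injective. By Rouch\'e's theorem it has a holomorphic inverse $\Theta$ on $|v|\le1+\frac78h$, with $|\Theta-v|\le h/32$. Cauchy's estimate gives $|\partial_w^2\Psi|\le C$ on the range of $\Theta$. In addition, $|\partial_t\Psi|+|\partial_t\partial_w\Psi|\le C\Lambda_1$ and $|\partial_t^2\Psi|\le C(\Lambda_1^2+\Lambda_2)$. With $\varrho=1+\frac34h$, define
\[
w_l(t)=\Theta\big(t,\varrho e^{2\pi\ii l/N}\big).
\]
Then \eqref{nodes} follows from these bounds, by differentiating $\Psi(t,\Theta(t,v))=v$ for the last two estimates.

Fix $w$ in one of the two regions of \eqref{ringfield} and put $H(v)=1/(w-\Theta(t,v))$. The mean of $H$ over the circle $|v|=\varrho$ is
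\[
\frac1{2\pi\ii}\oint_{|v|=\varrho}\frac{dv}{v\,(w-\Theta(t,v))}.
\]
If $|w|\ge1+h$, the only pole is $v=0$, and the mean equals $1/w$. If $0<|w|\le1+h/2$, there is a second pole at $v=\Psi(t,w)$, and the mean equals $1/w-\partial_w\Psi/\Psi=-f$. The case $w=0$ follows by continuity.

Thus $E$ is the difference between the mean of $H$ over $N$ equidistant points of the circle and its mean over the whole circle. The functions $H$, $\partial_wH$ and $\partial_tH$ are holomorphic on the annulus $||v|-\varrho|\le h/8$ and bounded there by $Ch^{-2}(1+\Lambda_1)$. Only Laurent coefficients whose index is a nonzero multiple of $N$ contribute to the difference. Estimating them by Cauchy's inequality and summing the geometric series gives the bound on $E$.
\end{proof}

\section{Lagrangian solutions with prescribed motion}\label{sec:2D}

Theorem \ref{T1} is a consequence of the following more precise result.

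\begin{theorem}\label{T1full}
Fix $1\le p<4/3$, numbers $\gamma_1,\dots,\gamma_M>0$, $K\ge1$ and $0<\eps<1/(2K)$. To every family of curves $z_1,\dots,z_M\in C^2(\R;\R^2)$ with
\[
|\dot z_i|\le K,\qquad|\ddot z_i|\le K,\qquad|z_i-z_j|\ge1/K\quad(i\ne j)
\]
one can associate a nonnegative Lagrangian solution $\omega\in C(\R;L^1\cap L^p)$ of \eqref{E} such that:
\begin{enumerate}
\item[(a)] $\omega(t)$ is supported in the discs $B_\eps(z_i(t))$ and has mass $2\pi\gamma_i$ in the $i$-th one;
\item[(b)] $\omega(t)$ depends only on the restriction of the curves to $(-\infty,t]$;
\item[(c)] if all curves have the same constant velocity $v$, then $\omega(t,x)=\omega(0,x-tv)$.
\end{enumerate}
\end{theorem}

The case $M=1$, together with \eqref{obstruction}, gives the following.

\begin{corollary}\label{Cor}
Let $1\le p<4/3$ and $\eps>0$.
\begin{enumerate}
\item[(i)] For every $v\ne0$ there is a nonzero, nonnegative, compactly supported $\bar\omega\in L^p$ such that $\bar\omega(x-tv)$ is a Lagrangian solution. It is not a weak solution.
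\item[(ii)] There is a nonzero, nonnegative, compactly supported $\omega_0\in L^p$ with the following property. For every $C^2$ curve $z$ with $|\dot z|,|\ddot z|\le1$ and $z=0$ for $t\le0$, some Lagrangian solution with datum $\omega_0$ is supported in $B_\eps(z(t))$ at all times $t\ge0$.
\end{enumerate}
\end{corollary}

To set up the iteration, consider a finite family of \emph{vortices} $(\gamma_i,r_i,z_i)_{i\in I}$, with strengths $\gamma_i>0$, radii $r_i>0$ and centres $z_i\in C^2(\R;\C)$. It represents the vorticity
\begin{equation}\label{patches}
\sum_{i\in I}\frac{2\gamma_i}{r_i^2}\,\mathbf 1_{B_{r_i}(z_i(t))}.
\end{equation}
The \emph{defect} of the $i$-th vortex is
\[
e_i(t,\zeta)=\sum_{j\ne i}\frac{\gamma_j}{z_i(t)+\zeta-z_j(t)}-\ii\,\overline{\dot z_i(t)} .
\]
If the patches are disjoint, the velocity $u$ induced by \eqref{patches} satisfies
\begin{equation}\label{rigid}
\Big|u(t,x)-\dot z_i-\frac{\gamma_i}{r_i^2}(x-z_i)^\perp\Big|=|e_i(t,x-z_i)|\qquad\text{for }x\in B_{r_i}(z_i).
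\end{equation}
Our aim is to make all defects vanish. Given parameters $b\in(1,2)$, $\eta\in(0,1)$, $V\ge1$ and $m\in(0,1)$, we set
\[
m_n=m^{b^n},\qquad h_n=2^{-n},\qquad\sigma=\frac{1+b}{2b}\in\Big(\frac1b,1\Big).
\]

\begin{definition}[Configurations]
A family of at most $m_n^{-\eta}$ vortices is a configuration of order $n$ if the following hold at all times:
\begin{enumerate}
\item[C1)] the closed discs $D_i^n$ with centres $z_i$ and radii $(1+h_n)r_i$ are pairwise disjoint;
\item[C2)] $m_n^\sigma\le\gamma_i\le Vr_i/m_n$, \ $r_i\le1$, \ and \ $|\dot z_i|\le1/m_n$;
\item[C3)] $|e_i|\le m_n/r_i$ \ and \ $|\partial_te_i|\le3^n/r_i$ \ for $|\zeta|\le(1+h_n)r_i$.
\end{enumerate}
\end{definition}

The inductive step is the next proposition. Its proof is given in Subsection \ref{ss:proof}.

\begin{prop}\label{Pstep}
There is an absolute constant $C_1$ such that the following holds if $m$ is small enough in terms of $b,\eta,V$. Every configuration of order $n\ge0$ can be refined to one of order $n+1$ as follows. Each old vortex keeps its centre and radius. It hands over a strength $g\le m_n^{1-\eta}$, in equal parts, to $N$ new vortices of radius
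\[
r'=\frac{m_nm_{n+1}}{C_1V}\le r_i,
\]
whose discs in C1) lie in $D_i^n$. The numbers $g$ and $N$ depend only on $n$ and the parameters. The new centres at time $t$ depend only on the old centres up to time $t$. If all old centres have the same constant velocity, then the new ones have that velocity too.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T1full}]
Since $p<4/3$, we can choose $b>1$ and $\eta>0$ such that
\[
\theta:=1-2\eta-(1+b)\Big(2-\frac2p\Big)>0 .
\]
The defects of the given curves satisfy $|e_i|+|\partial_te_i|\le C_0$ for $|\zeta|\le1/(2K)$, where $C_0\ge1$ depends only on $K$ and the strengths. Take $r_i=m/C_0$ and $V=\max\{1,C_0\gamma_1,\dots,C_0\gamma_M\}$. For small $m$ this is a configuration of order $0$, and $2r_i<\eps$. Proposition \ref{Pstep} yields configurations of all orders. Let $\omega_n\in C(\R;L^1\cap L^p)$ be the corresponding vorticities \eqref{patches}.

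A patch of strength $\gamma$ and radius $r$ has $L^p$ norm $C\gamma r^{2/p-2}$. Therefore
\[
\sup_t\|\omega_{n+1}-\omega_n\|_{L^p}\le Cm_n^{-\eta}\,g\,(r')^{2/p-2}\le C_V\,m_n^\theta ,
\]
and the same bound holds in $L^1$. Hence $\omega_n$ converges to some $\omega\ge0$ in $L^1\cap L^p$, uniformly in time. Properties (a), (b) and (c) hold for every $\omega_n$, and so for $\omega$.

Once a vortex has appeared, its disc $B_i(t)=B_{r_i}(z_i(t))$ never changes in the iteration, and its strength decreases to a limit $\gamma_i^\infty\ge0$. The discs are pairwise disjoint, and
\[
\omega(t)=\sum_i\frac{2\gamma_i^\infty}{r_i^2}\,\mathbf 1_{B_i(t)} .
\]
The velocities $k*\omega_n$ converge to $u=k*\omega$ in $L^1_{loc}$. Letting $n\to\infty$ in \eqref{rigid} and using C3), we find
\[
u=\dot z_i+\frac{\gamma_i^\infty}{r_i^2}(x-z_i)^\perp\qquad\text{a.e.\ in }B_i(t).
\]
Consequently $\partial_t\mathbf 1_{B_i}+\nabla\cdot(u\mathbf 1_{B_i})=0$ for every $i$. If $\beta$ is bounded and $\beta(0)=0$, then $\beta(\omega)$ is a series of these indicator functions with bounded coefficients. Since the discs are disjoint and $u\in L^1_{loc}$, dominated convergence shows that $\omega$ is renormalized. By Theorem \ref{Tcnss} it is Lagrangian.
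\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Narrow convergence is metrized by the Kantorovich--Rubinstein distance with cost $\min\{|x-y|,1\}$. Given $\eps>0$, choose times $0=t_0<\dots<t_J=T$ such that $\mu_t$ oscillates by at most $\eps$ between consecutive ones. For a large $M$, choose empirical measures $\frac1M\sum_i\delta_{a_i^j}$ within distance $\eps$ of $\mu_{t_j}$. Between two such measures there is an optimal plan given by a permutation, so we may label the points in such a way that
\[
\frac1M\sum_i\min\{|a_i^j-a_i^{j+1}|,1\}\le3\eps\qquad\text{for all }j.
\]
Interpolate linearly, extend by constants and mollify slightly. This gives smooth curves $z_i$ whose empirical measure stays within $6\eps$ of $\mu_t$. For $i\ne j$ the range of $z_i-z_j$ is a compact null set. Hence, after almost any small translations of the individual curves, they stay a positive distance apart. It remains to apply Theorem \ref{T1full} with $\gamma_i=1/(2\pi M)$. The case $p\ge4/3$ was treated in Subsection \ref{ss:43}.
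\end{proof}

\subsection{Proof of Proposition \ref{Pstep}}\label{ss:proof}
In this proof $C$ denotes absolute constants that do not depend on $C_1$. With $c$ from Lemma \ref{Lring}, put $L=\max\{1,23/c\}$ and
\[
h=h_n,\qquad g=L3^nm_n,\qquad N=\big\lceil L3^n\log(1/m_n)\big\rceil,\qquad\tau=\frac{m_{n+1}}{2\cdot3^n}.
\]
A fixed power of $3^n\log(1/m_n)$ is smaller than any fixed negative power of $m_n$, for all $n$ at once, provided $m$ is small. By C2) we have $r_i\ge m_n^{1+\sigma}/V$, and thus $r'/r_i\le m_n^{b-1}$. We may therefore assume that
\begin{equation}\label{small}
gN^2\le\frac{m_n^\sigma}2,\qquad r'\le\frac{h\,r_i}{100N},\qquad r_i\ge m_n^3,\qquad N+1\le m_n^{-\eta(b-1)},
\end{equation}
and also that $g\le m_n^{1-\eta}$ and $\log(1/m)\ge C_1$.

\emph{The new vortices.} Let $\tilde e_i$ be the mollification of $e_i$ in $t$, at fixed $\zeta$, with a smooth probability kernel that averages over $(t-\tau,t)$. By C3),
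\begin{equation}\label{moll}
|e_i-\tilde e_i|\le\frac{m_{n+1}}{2r_i},\qquad|\partial_t(e_i-\tilde e_i)|\le\frac{2\cdot3^n}{r_i}.
\end{equation}
The function $f(t,w)=r_i\,\tilde e_i(t,r_iw)/g$ satisfies the hypotheses of Lemma \ref{Lring} with
\[
\Lambda_1=\frac1{m_n},\qquad\Lambda_2=\frac{C3^n}{m_nm_{n+1}} .
\]
Let $w_l$ be the resulting curves and put $\zeta_l=r_iw_l$. We place vortices of strength $g/N$ and radius $r'$ at the points $z_i+\zeta_l$, and we lower the strength of the $i$-th vortex to $\gamma_i-g$. We do this for every $i\in I$. The last two claims of the proposition are clear from the construction.

By \eqref{nodes} and \eqref{small}, the closed discs of radius $2r'$ around the new centres are disjoint and lie in the annulus
\begin{equation}\label{annulus}
(1+\tfrac12h)\,r_i<|z-z_i|<(1+\tfrac78h)\,r_i .
\end{equation}
This gives C1) at order $n+1$. The number of vortices is at most $(N+1)m_n^{-\eta}\le m_{n+1}^{-\eta}$.

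We check C2). For the old vortices, $\gamma_i-g\ge m_n^\sigma/2\ge m_{n+1}^\sigma$, and the other bounds are inherited. For the new ones, since $b\sigma>1$,
\[
m_{n+1}^\sigma\le\frac{m_n}{2\log(1/m_n)}\le\frac gN\le\frac{m_n}{C_1}=\frac{Vr'}{m_{n+1}},
\]
and their speed is at most $C/m_n\le1/m_{n+1}$.

\emph{The remainders.} By \eqref{ringfield}, the ring around $z_i$ has the field $-\tilde e_i$ on $D_i^{n+1}$ and the field $g/(z-z_i)$ outside $D_i^n$. In both cases this holds up to the remainder
\[
\frac g{r_i}\,E\Big(t,\frac{z-z_i}{r_i}\Big).
\]
In particular, outside $D_i^n$ the ring compensates the lowered strength up to this remainder. Since $hN\ge L\log(1/m_n)$, the function $E$ and its first derivatives are bounded by $m_n^{20}$. There are at most $1/m_n$ rings, all speeds are at most $C/m_n$, and $r_i\ge m_n^3$. Hence any sum $\mathcal R$ of remainders, evaluated at a fixed offset $\zeta$ from an old or new centre, satisfies
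\begin{equation}\label{rem}
|\mathcal R|+|\partial_t\mathcal R|\le Cm_n^{12}\le m_{n+1}/2 .
\end{equation}

\emph{The defects.} For an old vortex and $|\zeta|\le(1+h_{n+1})r_i$, the new defect is $e_i-\tilde e_i+\mathcal R$. Thus C3) at order $n+1$ follows from \eqref{moll} and \eqref{rem}.

For the new vortex at $z_i+\zeta_l$ and $|\zeta|\le2r'$, the defect is
\[
e=e_i(t,\zeta_l+\zeta)+\frac{\gamma_i-g}{\zeta_l+\zeta}+\sum_{l'\ne l}\frac{g/N}{\zeta_l-\zeta_{l'}+\zeta}-\ii\,\overline{\dot\zeta_l}+\mathcal R .
\]
Here $|\zeta_l+\zeta|\ge r_i$ and $|\zeta_l-\zeta_{l'}+\zeta|\ge r_i/N$, while
\[
|\dot\zeta_l|\le\frac{Cr_i}{m_n},\qquad|\ddot\zeta_l|\le\frac{C3^n}{m_nm_{n+1}} .
\]
By \eqref{annulus} and Cauchy's estimate, $|\partial_\zeta e_i|\le8m_n/(hr_i^2)$ at $\zeta_l+\zeta$. Using $gN^2\le\gamma_i$ and $m_n\le\gamma_i\le Vr_i/m_n$, we obtain
\begin{align*}
|e|&\le C\Big(\frac{m_n+\gamma_i+gN}{r_i}+\frac1{m_n}\Big)\le\frac{CV}{m_n},\\
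|\partial_te|&\le C\Big(\frac{3^n}{r_i}+\frac{\gamma_i+gN^2}{r_im_n}+\frac{3^n}{m_nm_{n+1}}\Big)\le\frac{C3^nV}{m_nm_{n+1}} .
\end{align*}
If $C_1$ is at least the last constant $C$ in each line, these bounds give $|e|\le m_{n+1}/r'$ and $|\partial_te|\le3^n/r'$. This is C3) for the new vortices. \qed

\section{Vanishing viscosity for the axisymmetric Euler equations}\label{sec:3D}

We now turn to the Navier--Stokes equations in $\R^3$,
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad\nabla\cdot u=0 .
\end{equation}
The detailed form of Theorem \ref{T2} is the following.

\begin{theorem}\label{T2full}
Let $T>0$. There are viscosities $\nu_n\to0$ and smooth solutions $u^n$ of \eqref{NS} on $[0,T]$, axisymmetric and without swirl, with vorticities $\omega^ne_\vartheta$, such that:
\begin{enumerate}
\item[(a)] The functions $\omega^n(0)$ are nonnegative, supported in a fixed compact subset of $\{r>0\}$, bounded in $L(\log L)^{1/2}$ and convergent in $L^1$.
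\item[(b)] We have $u^n\overset{*}{\rightharpoonup}u$ in $L^\infty((0,T);L^2)$ and $\omega^n\to\omega$ in $C([0,T];L^1_{loc})$. The function $\omega/r$ is a renormalized solution of the transport equation with velocity $u$, and it is constant along a volume-preserving flow of $u$.
\item[(c)] There is $W\in\R$ such that, with $\mathcal C_t=\{r=1,\ z=Wt\}$, every divergence-free $\varphi\in C_c^\infty((0,T)\times\R^3;\R^3)$ satisfies
\begin{equation}\label{force}
\iint\big(u\cdot\partial_t\varphi+u\otimes u:\nabla\varphi\big)\,dx\,dt=\pi\int_0^T\!\!\int_{\mathcal C_t}\varphi\cdot e_r\,d\mathcal H^1dt .
\end{equation}
\end{enumerate}
In particular, $u$ is not a weak solution of the Euler equations.
\end{theorem}

We will construct smooth travelling vortex rings by perturbing planar radial vortices, as in Fraenkel's classical work \cite{Fraenkel}. The new difficulty is that the estimates must be uniform while the profile degenerates. In this section, $A\lesssim B$ means $A\le CB$ with an absolute constant $C$.

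Introduce coordinates $x\in\R^2$ by $r=1+\eps x_1$ and $z-Wt=\eps x_2$. Write $x=\rho(\cos\theta,\sin\theta)$ and $s=\log\rho$. By Subsection \ref{ss:axi}, the function $\Phi=-\psi+\frac W2r^2+\text{const}$ satisfies $\mathcal L\Phi=\eps^2r\omega$, where
\[
\mathcal L=\Delta-\frac\eps r\,\partial_1 .
\]
The relative velocity $u-We_z$ is tangent to the level sets of $\Phi$. We therefore obtain a travelling Euler flow if $\omega/r=\eps^{-2}f(\Phi)$ in a disc $B_R$, with compact support in that disc, and $\omega=0$ elsewhere.

To define $f$, fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[4,\infty)$ and $0\le\chi'\le1/2$. For $n\ge8$ set
\[
\kappa(s)=\tfrac14\chi(-s)\chi(s+n)+2\chi(-s-n-\ell),\qquad\gamma(s)=\exp\int_0^s\kappa,\qquad\Phi_0=\int_0^s\gamma .
\]
Here $\ell=\Gamma^{-2}$, where $\Gamma=\gamma(-n)$ does not depend on $\ell$ and is comparable to $e^{-n/4}$. The profile has three parts:
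\begin{itemize}
\item a power-law vortex, with $\kappa=1/4$ on $[-n+4,-4]$;
\item an irrotational gap, with $\kappa=0$ and $\gamma=\Gamma$ on $[-n-\ell,-n]$;
\item a core in rigid rotation, with $\kappa=2$ for $s\le s_0:=-n-\ell-4$.
\end{itemize}
The function $\Phi_0$ is smooth on $\R^2$ and increasing in $\rho$. Define $f$ by $f(\Phi_0)=\Delta\Phi_0=\kappa\gamma\rho^{-2}$, and extend it by a constant below $\Phi_0|_{\rho=0}$. Then $f$ is smooth and nonnegative, it vanishes on $[0,\infty)$, and
\[
f'(\Phi_0)=-Q\rho^{-2},\qquad Q=2\kappa-\kappa^2-\kappa' .
\]
Note that $Q$ is bounded uniformly in $n$, that $Q=0$ for $s\le s_0$, and that $|\kappa'|\le1$.

Let $\hat\rho=\max\{\rho,e^{s_0}\}$, $\hat\gamma=\gamma(\log\hat\rho)$ and $w=\hat\rho/\hat\gamma$. Since $\kappa\le1/4$ on $[s_0+4,\infty)$,
\begin{equation}\label{weight}
w(s')\lesssim e^{-\frac34(s-s')}w(s)\quad\text{for }s_0\le s'\le s,\qquad\hat\gamma\gtrsim\hat\rho^{1/4}\quad\text{for }\rho\le e .
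\end{equation}
For $R\ge8$ we use the norms
\[
\|\phi\|_X=\sup_{B_R}\frac{|\phi|+\hat\rho\,|\nabla\phi|}{w},\qquad\|G\|_Y=\sup J+\int_{s_0}^{\log R}J\,ds,\qquad J(s)=\sup_{|x|=e^s}\frac{\hat\rho^2|G|}{w}.
\]
All functions below are even in $x_2$, and $P$ denotes the projection onto the angular modes $\cos j\theta$ with $j\ge2$. We proceed through three lemmas, starting with the linearized problem.

\begin{lemma}\label{Llin}
There is a linear operator $\mathcal T$ which assigns to a bounded function $G$ on $B_R$ and to $h=Ph\in C^2(S^1)$ a solution $\phi\in W^{2,4}(B_R)$ of
\[
\Delta\phi+Q\rho^{-2}\phi=G\quad\text{in }B_R,\qquad P\phi|_{\rho=R}=h,
\]
such that $\|\phi\|_X\lesssim\|G\|_Y+R^{-1}\|h\|_{C^2}$.
\end{lemma}

\begin{proof}
Write $\phi=\phi_0(s)+\phi_1(s)\cos\theta+P\phi$, and let $g_0$ and $g_1$ be the corresponding modes of $\rho^2G$. We solve for $\phi_0$ and $\phi_1$ with zero data at $s=-\infty$.

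The equation for $\phi_0$ is $\phi_0''+Q\phi_0=g_0$. For $s\le s_0$, direct integration gives
\begin{equation}\label{lowmodes}
|\phi_0|+|\phi_0'|\lesssim(\rho/\hat\rho)^2\,w\,\|G\|_Y .
\end{equation}
Outside three intervals of length $4$, the potential $Q$ is locally equal to one of the constants $0$ and $7/16$. Hence the propagator from $s'$ to $s$ is $O((1+s-s')^2)$. By Duhamel's formula and \eqref{weight}, the bound \eqref{lowmodes} holds for all $s$.

The equation for $\phi_1$ is $\phi_1''-(1-Q)\phi_1=g_1$. Its homogeneous version has the solution $y=\gamma e^{-s}$, which equals $1/w$ for $s\ge s_0$ and is a multiple of $e^s$ for $s\le s_0$. We take
\[
\phi_1=y\int_{-\infty}^s\frac{\mathcal W}{y^2},\qquad\mathcal W(s)=\int_{-\infty}^syg_1 .
\]
The integral term in the norm of $Y$ gives $|\mathcal W|\lesssim(\rho/\hat\rho)^3\|G\|_Y$. Together with \eqref{weight}, this shows that $\phi_1$ also satisfies \eqref{lowmodes}.

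For $P\phi$ we first prove an a priori bound. The function $A(s)=\|P\phi(s,\cdot)\|_{L^2(S^1)}$ satisfies, in distributions,
\[
A''\ge(4-Q)A-C\|G\|_Y/y .
\]
On the other hand, $(1/y)''=(1-Q-2\kappa')/y\le(3-Q)/y$. Hence $Z=yA$ obeys
\[
Z''+2(1-\kappa)Z'\ge Z-C\|G\|_Y,\qquad Z(-\infty)=0 .
\]
The maximum principle gives $Z\lesssim\|G\|_Y+R^{-1}\|h\|_{L^2}$. In particular the Dirichlet problem in the range of $P$ has a trivial kernel, so it is solvable by the Fredholm alternative. Finally, we apply the rescaled interior and boundary $W^{2,4}$ estimates on annuli of unit width in $s$, and on the disc $\rho\le e^{s_0+1}$. They turn the bound on $Z$ into the asserted bound in $X$.
\end{proof}

The second lemma provides the vortex rings.

\begin{lemma}\label{Lrings}
There is $R\ge8$ such that, for every sufficiently small $\mu>0$, there is $\eps\in(0,1/(2R))$ with the following property. For all $n\ge8$ there is a smooth Euler flow of finite energy which travels at a speed $W_n$ and has
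\[
\frac\omega r=\eps^{-2}f(\Phi)\mathbf 1_{B_R},\qquad\Phi=\Phi_0+\phi\ \text{ in }B_R,\qquad\|\phi\|_X\le\mu .
\]
The speeds $W_n$ are bounded.
\end{lemma}

\begin{proof}
Suppose that $\|\phi\|_X\le\mu$, and that $\mu R$ and $\eps R$ are small. Then $|\phi|\lesssim\mu R\hat\gamma$, whereas $\Phi_0$ changes by an amount comparable to $\hat\gamma$ when $\log\hat\rho$ changes by one. Therefore, at all values between $\Phi_0(x)$ and $\Phi_0(x)+\phi(x)$,
\begin{equation}\label{fbounds}
|f^{(j)}|\lesssim\hat\gamma^{1-j}\hat\rho^{-2}\quad(j=0,1,2),\qquad f=0\ \text{ if }s\ge1\text{ or }-n-\ell+1\le s\le-n-1 .
\end{equation}

\emph{The interior equation.} Put $\Phi=\Phi_0+\phi$ and $q(\phi)=r^2f(\Phi)$. The equation $\mathcal L\Phi=q(\phi)$ reads $\Delta\phi+Q\rho^{-2}\phi=G(\phi)$, where
\[
G(\phi)=\frac\eps r\,\partial_1\Phi+(r^2-1)f(\Phi)+\big[f(\Phi)-f(\Phi_0)-f'(\Phi_0)\phi\big].
\]
For $G(0)$ we have $J\lesssim\eps\hat\gamma^2$. Since $\Gamma^2\ell=1$, it follows that
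\[
\|G(0)\|_Y\lesssim\eps\log R .
\]
Now let $\phi,\phi'$ lie in the ball of radius $\mu$. For $G(\phi)-G(\phi')$, the bounds \eqref{fbounds} give $J\lesssim(\eps\hat\rho+\mu\,w\hat\gamma^{-1}\mathbf 1_{\rho\le e})\|\phi-\phi'\|_X$. By \eqref{weight} we have $w/\hat\gamma\lesssim\hat\rho^{1/2}$ for $\rho\le e$, and so
\[
\|G(\phi)-G(\phi')\|_Y\lesssim(\eps R+\mu)\|\phi-\phi'\|_X .
\]
Similarly, since $\int f(\Phi_0)\,dx=2\pi$ and $w\hat\rho^{-2}\lesssim\hat\rho^{-5/4}$ for $\rho\le e$,
\begin{equation}\label{qbounds}
\|q(\phi)\|_{L^1}\lesssim1,\qquad\|q(\phi)-q(\phi')\|_{L^1}\lesssim\|\phi-\phi'\|_X .
\end{equation}

\emph{Matching with the exterior flow.} For $q$ supported in $\{\rho\le e\}$, let $\mathcal Gq=-\psi$, where $\psi$ is given by \eqref{green} with $\omega=q/(\eps^2r)$. Then $\mathcal L\mathcal Gq=q$. By the expansion of $\mathsf F$, for $|x|=R$ and $|x'|\le e$ the kernel of $\mathcal G$ is
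\[
\frac1{2\pi}\log|x-x'|+a_\eps+O\big(C_R\,\eps|\log\eps|\big),
\]
where $a_\eps$ is a constant and the error is measured in $C^2$ with respect to $x$. Define $W(\phi)$ by requiring that $\eps RW(\phi)$ be the coefficient of $\cos\theta$ in $\phi-\mathcal Gq(\phi)$ on $\{\rho=R\}$. Then set
\[
h(\phi)=P\mathcal Gq(\phi)\big|_{\rho=R}+\tfrac14\eps^2R^2\,W(\phi)\cos2\theta .
\]
The projection $P$ of the logarithmic kernel is $O(R^{-2})$ in $C^2(S^1)$, and $q(0)$ is radial up to $O(\eps)$ in $L^1$. In view of \eqref{qbounds},
\[
\|h(0)\|_{C^2}\le C_R\,\eps|\log\eps|,\qquad\|h(\phi)-h(\phi')\|_{C^2}\le\big(CR^{-2}+C_R\,\eps|\log\eps|\big)\|\phi-\phi'\|_X .
\]

\emph{The fixed point.} Choose first $R$ large, then $\mu$ small, and finally $\eps$ small. By Lemma \ref{Llin}, the map $\phi\mapsto\mathcal T(G(\phi),h(\phi))$ is then a contraction of the ball $\{\|\phi\|_X\le\mu\}$, for every $n$. Let $\phi$ be its fixed point and put $W_n=W(\phi)$. These speeds are bounded by \eqref{qbounds}.

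We have $\frac12(r^2-1)=\eps x_1+\frac12\eps^2x_1^2$. Hence, by the definitions of $W$ and $h$, the function $\Phi-\mathcal Gq(\phi)-\frac12W_nr^2$ is constant on $\partial B_R$. It is annihilated by $\mathcal L$, so it is constant in $B_R$. Thus $\Phi$ is the relative stream function of the flow induced by $\omega=q(\phi)/(\eps^2r)$. Smoothness follows from elliptic regularity.
\end{proof}

Fix $R$, a small $\mu$, and $\eps$ as in Lemma \ref{Lrings}. Let $U_n$ and $\Omega_ne_\vartheta$ be the velocity and the vorticity of the $n$-th ring at time zero. The third lemma identifies their limit.

\begin{lemma}\label{Llim}
The functions $\Omega_n$ are bounded in $L(\log L)^{1/2}$. Along a subsequence, $W_n\to W$, $\Omega_n\to\Omega$ in $L^1$, $U_n\rightharpoonup U$ in $L^2(\R^3)$, and, in distributions,
\begin{equation}\label{defect}
U_n\otimes U_n\rightharpoonup U\otimes U+\pi\,(e_r\otimes e_r+e_z\otimes e_z)\,\mathcal H^1\llcorner\mathcal C_0 .
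\end{equation}
Moreover, $\Omega/r$, translated at speed $W$, is a Lagrangian and renormalized solution of the transport equation with the correspondingly translated velocity $U$.
\end{lemma}

\begin{proof}
On each annulus $\{a\le\rho\le R\}$, the function $\Phi_0$ and the relevant part of $f$ are independent of $n$ once $n$ is large. By elliptic regularity, a subsequence of the functions $\Phi$ converges smoothly on compact subsets of $B_R\setminus\{0\}$ to some $\bar\Phi$. The vorticities converge there as well, and the limit of $\omega/r$ is a function of $\bar\Phi$ in $B_R$.

By \eqref{fbounds}, $f(\Phi)\lesssim\rho^{-7/4}$ for $s\ge-n-1$. The remaining vorticity lies in the disc $s\le s_0+5$, where $f(\Phi)\lesssim\Gamma e^{-2s_0}$. This part has mass $O(\Gamma)$, and it contributes $O(\Gamma|s_0|^{1/2})=O(1)$ to $\int f\log^{1/2}(2+f)\,dx$. This proves the bound in $L(\log L)^{1/2}$ and, by dominated convergence, the convergence in $L^1$. By the Biot--Savart law, $U_n$ converges in $L^2$ outside every neighbourhood of $\mathcal C_0$.

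Next, for fixed small $a$ and large $n$,
\begin{gather*}
\int_{B_a}\nabla\Phi_0\otimes\nabla\Phi_0\,dx=\pi\Id\int_{-\infty}^{\log a}\gamma^2\,ds=\pi\Id\big(\Gamma^2\ell+O(a^{1/2})+O(\Gamma^2)\big),\\
\int_{B_a}|\nabla\phi|^2\,dx\lesssim\int_{B_a}\hat\gamma^{-2}\,dx\lesssim a^{3/2}.
\end{gather*}
Since $\Gamma^2\ell=1$, the gradients $\nabla\Phi$ are bounded in $L^2(B_R)$, and
\[
\nabla\Phi\otimes\nabla\Phi\rightharpoonup\nabla\bar\Phi\otimes\nabla\bar\Phi+\pi\Id\,\delta_0 .
\]
Now $U_n-W_ne_z=(\eps r)^{-1}(\partial_2\Phi\,e_r-\partial_1\Phi\,e_z)$, and the volume element is $\eps^2r\,dx\,d\vartheta$. Hence $U_n$ is bounded in $L^2(\R^3)$, and \eqref{defect} follows.

Away from $\mathcal C_0$ the limit is smooth, and $U-We_z$ is tangent to the level sets of $\bar\Phi$. Near the origin the limit of $\Phi_0$ exceeds its central value by at least $c\rho^{1/4}$, with $c>0$, while $|\phi|\lesssim\mu\rho^{3/4}$. So $\bar\Phi$ is continuous at the origin and has a strict minimum there. Trajectories starting off the circle therefore never reach it. They define a global volume-preserving flow along which $\Omega/r$ is constant.

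For bounded $\beta\in C^1$, the function $\beta(\Omega/r)$ solves the transport equation off the moving circle. A cut-off at distance $a$ from the circle has a gradient that is bounded in $L^2$ uniformly in $a$, and $U\in L^2$. Letting $a\to0$ shows that the equation holds everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2full}]
The travelling ring $v^n(t)=U_n(\cdot-W_nte_z)$ solves the Euler equations and belongs to $C([0,T];H^3(\R^3))$. For any such solution, the Navier--Stokes solutions with the same datum exist on $[0,T]$ for small $\nu$ and converge to it in $C([0,T];H^3)$ as $\nu\to0$; see \cite{Masmoudi}. They are smooth, axisymmetric and without swirl. Choose $\nu_n\le1/n$ so small that the corresponding solution $u^n$ satisfies
\[
\sup_{t\le T}\|u^n-v^n\|_{H^3}\le\frac1n .
\]
Along the subsequence of Lemma \ref{Llim}, statements (a) and (b) hold with $u(t)=U(\cdot-Wte_z)$.

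Let $\varphi$ be as in (c). We pass to the limit in the weak formulation for $v^n$, using \eqref{defect}, and get
\[
\iint\big(u\cdot\partial_t\varphi+u\otimes u:\nabla\varphi\big)\,dx\,dt=-\pi\int_0^T\!\!\int_{\mathcal C_t}(\Id-e_\vartheta\otimes e_\vartheta):\nabla\varphi\,d\mathcal H^1dt .
\]
Since $\varphi$ is divergence-free, the integrand on the right equals $-e_\vartheta\cdot\partial_\vartheta\varphi$. An integration by parts along the circle gives \eqref{force}.

Finally, choose a compactly supported divergence-free field that equals $re_r-2ze_z$ near all the circles $\mathcal C_t$, and multiply it by a nonnegative bump function of time. For this $\varphi$ the right-hand side of \eqref{force} is positive. Hence $u$ is not a weak solution of the Euler equations.
\end{proof}

\end{document}
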